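# Local pseudolocality and strong uniqueness of three-dimensional Ricci flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a complete 3-manifold of bounded curvature has only one complete Ricci flow, for as long as Shi's solution exists. We assume no curvature bound on the flow, and no noncollapsing or sign condition on the initial metric. The main tool is a purely local form of Perelman's pseudolocality theorem, valid for incomplete flows in every dimension. Its proof adapts Picerni's derivation of volume growth from a Harnack inequality.

## 1. Introduction

A Ricci flow is a solution of $\partial_tg=-2\,\mathrm{Ric}$ that is smooth on $M\times[0,T]$, where $M^n$ is connected. It is *complete* if every $g_t$ is complete. We write $|Rm|$ for the largest absolute value of a sectional curvature. Geodesic loops are nonconstant and may have a corner at their base point.

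A complete metric of bounded curvature has a complete Ricci flow of bounded curvature (Shi [S]), which is unique in that class (Chen–Zhu [CZ]). The *strong uniqueness problem* asks whether it is unique among all complete flows. The best previous results are the following.

- Topping [T] settled dimension two.
- In dimension three, B.-L. Chen [C] treated bounded nonnegative sectional curvature. Lee [L] treated uniformly noncollapsed metrics with $\mathrm{Ric}\ge0$.
- In all dimensions, Huang and Peng [HP1] treated flat metrics, and metrics with Ricci curvature bounded below and uniformly positive injectivity radius. In [HP2] they proved pseudolocality for arbitrary complete flows.

For $n\ge3$, each of these results needs a sign condition or uniform noncollapsing. We remove both in dimension three.

**Theorem 1.** *Let $(M^n,g_0)$ be complete with bounded curvature. Assume one of the following.*

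*(a) $n=3$.*

*(b) There are a compact set $K$ and $\varepsilon>0$ such that no geodesic loop in $M\setminus K$ of length at most $\varepsilon$ is null-homotopic in $M\setminus K$.*

*Then every complete Ricci flow starting at $g_0$ agrees with the maximal complete solution of bounded curvature, as long as both exist.*

Case (b) includes $\mathbb R^2\times\mathbb T^{n-2}$ with a hyperbolic cusp, where even the universal cover has injectivity radius zero. The general case $n\ge4$ is not settled here.

To treat collapsed regions we pass to covers of open subsets. These are incomplete, so we need a local pseudolocality theorem. Put $c_\tau=n+\frac n2\log(4\pi\tau)$ and
$$\mathcal W(u,g,\tau)=\int\Big[\tau\big(4|\nabla\sqrt u|^2+Ru\big)-u\log u-c_\tau u\Big]dg .$$
Let $\mu(\Omega,g,\tau)$ be the infimum of $\mathcal W(\varphi^2,g,\tau)$ over smooth (equivalently, Lipschitz) $\varphi$ with compact support in $\Omega$ and $\int\varphi^2=1$. Let $\nu(\Omega,g,\tau)=\inf_{0<s\le\tau}\mu(\Omega,g,s)$.

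**Theorem 2.** *For $n\ge2$ and $\alpha>0$ there is $\delta>0$ with the following property. Let $g_t$ be a possibly incomplete Ricci flow on $M^n\times[0,T]$, with $T\le\delta r^2$. Suppose that $B_t(x_0,r)\Subset M$ for every $t$, and that*
$$\nu(B_0(x_0,r),g_0,2T)\ge-\delta .$$
*Then $|Rm|\le\alpha/t$ on $B_t(x_0,r/4)$ for $0<t\le T$.*

Perelman's hypotheses imply the entropy hypothesis. Indeed, if $R\ge-r^{-2}$ on $\Omega$ and the isoperimetric constant of $\Omega$ is at least $\lambda$ times the Euclidean one, then $\nu(\Omega,g,\tau)\ge n\log\lambda-\tau/r^2$ [W1, Lemma 3.5].

Pseudolocality was known for complete flows of bounded curvature [P, CTY, W2], and most recently for all complete flows [HP2]. Chen [C] has local estimates in dimensions two and three. For incomplete initial data, Cheng [Ch] constructs *one* flow satisfying the estimate. Theorem 2 applies to *every* flow whose evolving balls are relatively compact. That condition cannot be dropped, by Topping's example described in [Ch].

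**Method.** Picerni [Pi] shows that the volume growth assumption in the definition of RCD spaces is redundant. He uses Bochner's inequality without conservation of mass, derives a Harnack inequality, and integrates it against the $L^1$ bound for the heat flow.

We use a heat flow that deliberately loses mass near the edge of a ball. Picerni's argument then bounds the volume of that ball, with no curvature information away from its centre (§3). The volume bound controls the entropy carried off by the lost mass, which gives local entropy monotonicity (§4) and Theorem 2 (§5). Theorem 1 then reduces to a statement about short loops (§6), which we prove with linking numbers (§7).

## 2. An absorbing potential

In §§2–4, $C$ denotes constants depending only on $n$, and $T$ is smaller than a dimensional constant. We assume
$$B_t(x_0,1)\Subset M\quad(0\le t\le T),\qquad |Rm|\le1/t\ \text{ on }B_t(x_0,\sqrt t)\quad(0<t\le T).\tag{H}$$

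Let $\rho(x,t)=d_t(x_0,x)$ and $\Box=\partial_t-\Delta$. For $t$ near $s$, the metrics $g_t$ and $g_s$ are uniformly close on the closure of $B_s(x_0,1)$. Hence, for $r<1$, the set $\{\rho\le r\}\subset M\times[0,T]$ is compact and $\rho$ is Lipschitz on it. This uses only the first half of (H).

Differential inequalities for nonsmooth functions are meant in the barrier sense. That is, they hold at each point for a smooth function touching from below (for subsolutions) or from above (for supersolutions). Perelman's distance estimate [P, Lemma 8.3(a)] gives
$$\Box\rho\ge-2n/\ell\quad\text{on }\{\ell<\rho<1\},\qquad\text{whenever }0<\ell\le\sqrt t.\tag{1}$$

Fix a smooth function $\phi$ with $\phi=1/4$ on $[0,1/2]$, $\phi=0$ on $[7/8,\infty)$ and $-1\le\phi'\le0$. For a large dimensional constant $C_0$, set
$$z=\phi(\rho)-C_0\sqrt t,\qquad\Omega_t(a)=\{z(\cdot,t)>a\}.$$
Then $\Box z\le0$, $|\nabla z|\le1$ and $B_t(x_0,1/2)\subset\Omega_t(1/8)$.

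It is convenient to work on a closed manifold. Let $N$ be the double of a compact smooth domain whose interior contains the projection of $\{\rho\le7/8\}$. Extend $g_t$ from a neighbourhood of that projection to a smooth family of metrics on $N$, and extend $z$ by $-C_0\sqrt t$. Write
$$\partial_tg=-2\,\mathrm{Ric}+\Theta,\qquad S=R-\tfrac12\operatorname{tr}\Theta,\qquad\Box^*=-\partial_t-\Delta+S.$$
Thus $\partial_t\,dg=-S\,dg$, and $\Theta=0$ on $\{z>0\}$.

Fix $a\ge0$, $t_1\in(0,T]$ and $0<\sigma\le t_1/2$. Put
$$t_0=t_1-\sigma,\qquad d=\sigma^{1/4},\qquad\zeta=(z-a)_++\eta .$$
Here $\eta\in(0,d/4)$ is so small that $|R|+|\Theta|\le\eta^{-2}$ on $N\times[0,T]$. No constant below depends on $N$ or $\eta$. We have
$$\zeta\le1,\qquad\Box\zeta\le0,\qquad|\nabla\zeta|\le1,\qquad|\Theta|\le\zeta^{-2}\mathbf 1_{\{\zeta=\eta\}} .$$

As in [C],
$$R>-3n\zeta^{-2}-n/t.\tag{2}$$
Indeed, a first zero of $R+3n\zeta^{-2}+n/t$ would lie in $\{z>a\}$, where $\Box R\ge\frac2nR^2$. At that point, $\Box$ of this function is at least $\frac2nR^2-18n\zeta^{-4}-n/t^2>0$, which is impossible.

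There is a smooth $V\ge0$ on $N\times[t_0,t_1]$ with
$$(4n+11)\zeta^{-2}-\frac C\sigma\le V\le C\zeta^{-2},\qquad|\nabla\sqrt V|\le C\zeta^{-2},\qquad V=0\text{ on }\{\zeta\ge d/2\}.\tag{3}$$
To construct it, choose a smooth $\xi$ with $\zeta/2\le\xi\le\zeta$ and $|\nabla\xi|\le2$. Choose a smooth $\beta$ with $(s-1)_+\le\beta(s)\le s_+$ and $0\le\beta'\le1$. Then $V=2(4n+11)\,\beta(\xi^{-1}-4/d)^2$ satisfies (3).

Since $t_0\ge\sigma$, (2) and (3) give
$$S+V\ge-C/\sigma.\tag{4}$$

## 3. Volume growth from a Harnack inequality

**Lemma 3.** *Under (H), $\operatorname{Vol}_t\Omega_t(1/16)\le e^{C/t}$ for $0<t\le T$.*

*Proof.* Fix $t_1$. Use §2 with $a=0$ and $\sigma=ct_1$, where $c=c(n)$ is chosen below. Let $\ell=\sqrt{t_1}/8$. By (H) and Bishop's inequality, there is a smooth $0<h_0\le1$ on $N$ with $h_0=1$ on $B_{t_0}(x_0,3\ell)$ and $\int h_0\,dg_{t_0}\le C$. Solve
$$(\Box+V)h=0,\qquad h(t_0)=h_0.$$
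Then $0<h\le1$, and (4) gives
$$\int h\,dg_{t_1}\le C.\tag{5}$$

Let $\psi$ be smooth and nonincreasing, equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. The potential $V$ vanishes where $\psi(\rho/\ell)\ne0$. So, by (1), the function $\psi(\rho/\ell)-C_1(t-t_0)/t_1$ is a subsolution of $\Box+V$ for a dimensional constant $C_1\ge1$. Taking $c=1/(2C_1)$ gives $h(x_0,t_1)\ge1/2$.

We spread this lower bound by a gradient estimate of Souplet–Zhang type [SZ]. Put
$$w=-\log h+\frac1{t-t_0}\ge1,\qquad p=|\nabla w|,\qquad\mathcal L=\Box+2\nabla w\cdot\nabla .$$
The Ricci term in Bochner's formula cancels against the evolution of the metric. Therefore, where $p>0$,
$$\mathcal Lw\ge p^2-w^2,\qquad\mathcal Lp\le|\nabla V|+|\Theta|p,\qquad\mathcal L\zeta\le2p .$$

The function $G=\zeta p/w$ tends uniformly to $0$ as $t\downarrow t_0$. At a positive maximum of $G$ we have $\nabla\log p=\nabla\log w-\nabla\log\zeta$. Using $\mathcal L\log X=\mathcal LX/X+|\nabla\log X|^2$, we obtain there
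$$0\le\mathcal L\log G\le\frac{C}{\zeta^3p}+\frac3{\zeta^2}+\frac{2p}\zeta+\frac{2p}{w\zeta}-\frac{p^2}w+w .$$
Multiplying by $\zeta^2/w$ gives $G^2\le C/G+4G+4$. Hence $|\nabla\log w|\le C/\zeta$ everywhere.

A minimizing $g_{t_1}$-geodesic from $x_0$ to $y\in\Omega_{t_1}(1/16)$ has length less than $1$, and $\zeta\ge1/16$ along it. Thus $w(y,t_1)\le Cw(x_0,t_1)\le C/t_1$, so $h(y,t_1)\ge e^{-C/t_1}$. Integrate this over $y$ and use (5). ∎

## 4. Local entropy monotonicity

Let $\Phi(u)=u\log(e+u)$. This function is convex, and it satisfies $\Phi(u)\ge u$ and $0\le u\Phi'-\Phi\le\Phi$.

**Lemma 4.** *In the setting of §2, let $\tau>0$, $\tau+\sigma\le1$ and $D\ge0$. Suppose that $\mu(\Omega_{t_0}(a),g_{t_0},\tau+\sigma)\ge-D$. Then every $\varphi\in C_c^\infty(\Omega_{t_1}(a+d))$ with $\int\varphi^2dg_{t_1}=1$ satisfies*
$$\mathcal W(\varphi^2,g_{t_1},\tau)\ge-D-\sigma^2\int\Phi(\varphi^2)\,dg_{t_1}.$$

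*Proof.* Solve $(\Box^*+V)u=0$ backwards on $N$ from
$$u(t_1)=\frac{\varphi^2+\epsilon}{1+\epsilon\operatorname{Vol}_{t_1}N}.$$
The solution is smooth and positive, and has mass at most $1$. Write $s=\tau+t_1-t$, $u=(4\pi s)^{-n/2}e^{-f}$ and $A=\mathrm{Ric}+\nabla^2f-g/(2s)$.

*Step 1: evolution.* Perelman's variation formulas [P, §§1.1, 3.1] give
$$\begin{aligned}\frac d{dt}\mathcal W(u,g_t,s)={}&s\int\big(2|A|^2-\langle\Theta,A\rangle\big)u\\&+s\int\Big(V\frac{|\nabla u|^2}u+2\nabla V\cdot\nabla u+VRu\Big)-\int Vu\,(\log u+1+c_s).\end{aligned}$$
The $\Theta$ term is the variation of the metric with $u\,dg$ fixed. The second line is the variation $\delta u=Vu$.

Completing squares gives
$$2|A|^2-\langle\Theta,A\rangle\ge-\tfrac18|\Theta|^2,\qquad V\frac{|\nabla u|^2}u+2\nabla V\cdot\nabla u\ge-4|\nabla\sqrt V|^2u .$$
With (2), (3) and $c_s\le C$, we obtain
$$\frac d{dt}\mathcal W(u,g_t,s)\ge-\frac C\sigma\int_{\{\zeta\le d/2\}}\zeta^{-4}\Phi(u)\,dg_t.\tag{6}$$

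*Step 2: cutoff at time $t_0$.* Let $\chi=\sin\vartheta$, where $\vartheta=0$ on $\{\zeta\le d/4\}$, $\vartheta=\pi/2$ on $\{\zeta\ge d/2\}$ and $|\nabla\vartheta|\le C/d$. Then $|\nabla(\chi\sqrt u)|^2\le|\nabla\sqrt u|^2+|\nabla\vartheta|^2u$. Using (2) and $-\chi^2\log\chi^2\le1$, we get
$$\mathcal W(\chi^2u,g_{t_0},\tau+\sigma)\le\mathcal W(u,g_{t_0},\tau+\sigma)+\frac C\sigma\int_{\{\zeta\le d/2\}}\zeta^{-2}\Phi(u)\,dg_{t_0}.\tag{7}$$
The function $\chi^2u$ has compact support in $\Omega_{t_0}(a)$ and mass $m\le1$. So the left side of (7) is at least $-mD-m\log m\ge-D$.

*Step 3: the error terms.* Put
$$k_0=\zeta^{-2}\exp\Big(\frac{d/2-\zeta}{\sqrt\sigma}\Big).$$
This is a decreasing function of $\zeta$, and $\Box k_0\ge-(10\zeta^{-2}+2/\sigma)k_0$. Let $k$ solve
$$(\Box+V)k=\zeta^{-2}k_0,\qquad k(t_0)=k_0(t_0).$$
By (3) and the maximum principle, $0\le k\le e^{C(t-t_0)/\sigma}k_0$.

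By (4),
$$(\Box^*+V)\Phi(u)=-\Phi''|\nabla u|^2-(S+V)(u\Phi'-\Phi)\le\frac C\sigma\Phi(u).$$
Consequently
$$\frac d{dt}\int k\,\Phi(u)\ge\int\zeta^{-2}k_0\,\Phi(u)-\frac C\sigma\int k\,\Phi(u).$$
Integrating in time gives
$$\int k_0\Phi(u)\,dg_{t_0}+\int_{t_0}^{t_1}\!\!\int\zeta^{-2}k_0\Phi(u)\,dg_t\,dt\le C\int k_0\Phi(u)\,dg_{t_1}.$$

On $\{\zeta\le d/2\}$ we have $k_0\ge\zeta^{-2}$, so this controls the errors in both (6) and (7). On the support of $\varphi$ we have $\zeta(\cdot,t_1)\ge d$. Letting $\epsilon\to0$, the total error is at most
$$C\sigma^{-3/2}\exp\big(-\tfrac12\sigma^{-1/4}\big)\int\Phi(\varphi^2)\,dg_{t_1}.$$
The coefficient is at most $\sigma^2$, because $\sigma\le T$ is small. ∎

**Theorem 5.** *Assume (H). Let $0<t\le T$, $\tau>0$, $t+\tau\le1$ and $D\ge0$. If $\nu(B_0(x_0,1),g_0,t+\tau)\ge-D$, then*
$$\nu(B_t(x_0,1/2),g_t,\tau)\ge1-e^{Ct}(1+D).$$

*Proof.* Set $D(a,t,\tau)=\max\{0,-\mu(\Omega_t(a),g_t,\tau)\}$. Suppose that $a\ge1/16$ and $\sigma\le\min\{t/2,\tau\}$. Let $u=\varphi^2$ be a probability density supported in $\Omega_t(a+\sigma^{1/4})$. Jensen's inequality and Lemma 3 give
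$$\int\Phi(u)\le\int u\log u+\log\big(1+e\operatorname{Vol}_t\Omega_t(1/16)\big)\le\int u\log u+\frac C\sigma .$$

Apply Lemma 4 at the scale $(1-\sigma^2)\tau$, and put $\tau'=(1-\sigma^2)\tau+\sigma$. Since $\sigma\le\tau\le1$, we have $|c_{(1-\sigma^2)\tau}-(1-\sigma^2)c_\tau|\le C\sigma$. We obtain
$$(1-\sigma^2)\,\mathcal W(u,g_t,\tau)\ge-D(a,t-\sigma,\tau')-C\sigma .$$
Therefore
$$1+D(a+\sigma^{1/4},t,\tau)\le e^{C\sigma}\big(1+D(a,t-\sigma,\tau')\big).\tag{8}$$

We iterate with a summable loss of radius, as in [Ho, Ch]. Start from $(a_0,s_0,\tau_0)=(1/8,t,\tau)$ and define
$$\sigma_j=\min\{s_j/2,\tau_j\},\quad a_{j+1}=a_j-\sigma_j^{1/4},\quad s_{j+1}=s_j-\sigma_j,\quad\tau_{j+1}=(1-\sigma_j^2)\tau_j+\sigma_j .$$
While $\sigma_j=\tau_j$, the scale $\tau_j$ grows by a factor of at least $3/2$ at each step. Afterwards, $s_j$ and $\sigma_j$ halve at each step. Hence
$$s_j\to0,\qquad\sum\sigma_j=t,\qquad\sum\sigma_j^{1/4}\le Ct^{1/4}\le\tfrac1{16},\qquad\tau_j\uparrow\tau_\infty\le t+\tau .$$

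For large $j$, the set $\Omega_{s_j}(a_j)$ lies in $\overline B_0(x_0,9/10)$, where $g_{s_j}\to g_0$ smoothly. Multiply test functions by $(dg_{s_j}/dg_0)^{1/2}$ and use the hypothesis at a scale slightly below $\tau_\infty$. This shows that $\limsup_jD(a_j,s_j,\tau_j)\le D$.

Now (8) gives $1+D(1/8,t,\tau)\le e^{Ct}(1+D)$. The same argument applies to every smaller $\tau$. ∎

## 5. Proof of Theorem 2

Scale so that $r=1$, and assume $\alpha\le1/2$. It suffices to prove the theorem under the additional hypothesis (H). Indeed, (H) holds on a maximal interval $[0,T']$ with $T'>0$. The conclusion on that interval improves (H) strictly, so compactness of $\{\rho\le1/4\}$ forces $T'=T$.

Suppose there are counterexamples satisfying (H) with $\delta\to0$. By Theorem 5,
$$\nu(B_t(x_0,1/2),g_t,t)\ge-C\delta\qquad(0<t\le T).\tag{9}$$
The rest is Perelman's blow-up argument [P, §10].

Put $\Lambda=\frac1{20}\sqrt{\alpha/T}$, so that $\Lambda\to\infty$. Start from a point where $\rho<1/4$ and $Q:=|Rm|>\alpha/t$. Whenever possible, move to a point at a time $t'$ no later than the current one, at which $|Rm|\ge\max\{4Q,\alpha/t'\}$ and $\rho$ has increased by at most $\Lambda Q^{-1/2}$. All these points lie in the compact set $\{\rho\le2/5\}$, so the process stops at some $(\bar x,\bar t)$.

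At that point $Q\ge\alpha/\bar t$, and $|Rm|\le4Q$ on
$$\{\bar t-\alpha/(2Q)\le t\le\bar t,\quad\rho\le\rho(\bar x,\bar t)+\Lambda Q^{-1/2}\}\subset\{\rho<1/2\}.$$
By the local distance estimate [P, Lemma 8.3(b)], as in [P, §10, Claim 2], this set contains
$$B_{\bar t}(\bar x,c\Lambda Q^{-1/2})\times[\bar t-\alpha/(2Q),\bar t]$$
for some $c=c(n)>0$.

Rescale by $Q$. Inequality (9) gives noncollapsing [P, §4]. So a subsequence converges to a complete flow on $(-\alpha/2,0]$ with $|Rm|\le4$ and $|Rm|(x_\infty,0)=1$. By (9), every time slice of the limit has $\mu\ge0$ at all scales $\tau\le\alpha/2$.

On a complete flow of bounded curvature, the entropy of the conjugate heat kernel based at $(x_\infty,0)$ is nonpositive and satisfies Perelman's monotonicity formula [CTY]. Here it is also nonnegative, so it vanishes. The limit is therefore a shrinking soliton with singular time $0$. Its curvature stays bounded as $t\uparrow0$, so it is flat. This is a contradiction. ∎

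**Corollary 6.** *There are $c_*,C_*>0$, depending only on $n$, with the following property. Suppose that $T\le c_*r^2$ and that $B_t(x_0,r)\Subset M$ for all $t\le T$. Suppose also that $|Rm(g_0)|\le r^{-2}$ on $B_0(x_0,r)$ and $\operatorname{inj}_{g_0}(x_0)\ge r$. Then $|Rm|(x_0,t)\le C_*r^{-2}$ for all $t\le T$.*

*Proof.* For small $\theta=\theta(n)$, the ball $B_0(x_0,\theta r)$ is almost Euclidean. Theorem 2 then gives $|Rm|\le1/t$ on $B_t(x_0,r')$, where $r'=\theta r/4$.

Now apply Chen's local estimate [C, Theorem 3.1]. It says that if the balls $B_t(x_0,r')$ are relatively compact, with $|Rm|\le1/t$ on them and $|Rm|\le(r')^{-2}$ initially, then $|Rm|(x_0,t)\le C(n)(r')^{-2}$. ∎

## 6. Proof of Theorem 1

Write $N_\varepsilon(E)$ for the open $\varepsilon$-neighbourhood of $E$ with respect to $g_0$. Consider the following property of a closed set $E$.

$(*)_\varepsilon$ *Every $y\in E$ is the base point of a $g_0$-geodesic loop of length at most $\varepsilon$ that is null-homotopic in $N_\varepsilon(E)$.*

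**Lemma 7.** *Let $g_t$ be a complete Ricci flow with $|Rm(g_0)|\le1$, and let $0<\varepsilon\le1$. If $T\le T(n,\varepsilon)$, then the closed set*
$$E_T=\Big\{y:\max_{0\le t\le T}|Rm|(y,t)\ge32C_*\varepsilon^{-2}\Big\}$$
*satisfies $(*)_\varepsilon$.*

*Proof.* For small $T$ we have $g_t\ge g_0/4$ outside $E_T$. Let $y\in E_T$, and let $U$ be the component of $N_\varepsilon(E_T)$ containing $y$.

A path from $y$ that leaves $U$ contains a segment outside $E_T$ of $g_0$-length at least $\varepsilon$. So its $g_t$-length is at least $\varepsilon/2$. By completeness, $\overline B_t(y,\varepsilon/4)$ is a compact subset of $U$. Geodesics lift to the universal cover $\widetilde U$, so $B_t(\tilde y,\varepsilon/4)\Subset\widetilde U$ for every $t\le T$.

Suppose the required loop at $y$ does not exist. Klingenberg's lemma then gives $\operatorname{inj}_{g_0}(\tilde y)\ge\varepsilon/4$. Corollary 6, applied on $\widetilde U$, gives $|Rm|(y,t)\le16C_*\varepsilon^{-2}$ for all $t\le T$. This contradicts $y\in E_T$. ∎

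The next proposition is proved in §7.

**Proposition 8.** *There is $\varepsilon\in(0,1)$ with the following property. Let $(M^3,g_0)$ be complete and oriented, with $|Rm|\le1$. If a closed set $E$ satisfies $(*)_\varepsilon$ and $N_1(E)\ne M$, then $E$ is empty.*

*Proof of Theorem 1.* Scale so that $|Rm(g_0)|\le1$. We may assume $C_*\ge1$ and $\varepsilon\le1$. Since the flow is smooth, $E_T$ misses any given compact set once $T$ is small.

In case (b), take $T$ so small that $N_\varepsilon(E_T)\cap K=\emptyset$. Lemma 7 gives $E_T=\emptyset$.

In case (a), pass to the orientation cover if necessary, and take $\varepsilon$ from Proposition 8. For small $T$ we have $N_1(E_T)\ne M$, so again $E_T=\emptyset$.

Thus the flow has bounded curvature on some initial interval, and by [CZ] it agrees there with Shi's solution. Agreement on $[0,t]$ is a closed condition in $t$. We can restart the argument at any such $t$ at which both flows continue, provided that the hypothesis of the theorem still holds.

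This is automatic in case (a). In case (b), given bounded curvature, the hypothesis is equivalent to the following: for some compact $K$, the universal covers of the components of $M\setminus K$ are uniformly volume noncollapsed at a small fixed scale, away from a bounded neighbourhood of $K$. The equivalence follows from Klingenberg's lemma and the Cheeger–Gromov–Taylor injectivity radius estimate, after enlarging $K$. This condition passes from $g_0$ to the uniformly equivalent metric $g_t$. ∎

## 7. Proof of Proposition 8

We use four standard facts about complete manifolds with $|Rm|\le1$.

**(A) Transport of short loops** (see [BK]). Given $\lambda,\delta>0$, the following holds for every sufficiently short geodesic loop $\gamma$. Along any path of length at most $\lambda$ from its base point $y$, there is a continuous family of geodesic loops of length at most $\delta$, based at the points of the path. The first of these is homotopic in $B(y,\delta)$ to a power of $\gamma$.

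Here is the reason. Pull the metric back by $\exp_y$ to a unit ball. Then $\gamma$ defines a local isometry without fixed points. A bounded power of it has small rotational part, and so is close to the identity. That power is not the identity, since otherwise the centre of mass of a small finite orbit would be fixed by $\gamma$. By Rauch comparison, it continues along the path with small displacement.

**(B) Local fibration** [F1, F2, CFG]. Let $M_i$ be oriented 3-manifolds of diameter at least $1$, with $\operatorname{inj}(p_i)\to0$. After passing to a subsequence, there are $k\in\{1,2\}$, open sets $O_i\subset B(p_i,1/2)$ and trivial bundles
$$f_i:O_i\to\{x\in\mathbb R^k:|x|<5\}$$
with fibre $\mathbb T^{3-k}$, with these properties:

- the fibres have intrinsic diameter tending to $0$;
- $df_i$ is uniformly bi-Lipschitz on horizontal vectors;
- the universal covers of $O_i$ have injectivity radius uniformly bounded below over $\{|f_i|\le4\}$.

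This is the fibration theorem over a small ball about a regular point of the limit space.

**(C) Graph structure** [CG]; see also [R]. For $\delta>0$ there is $\iota>0$ with the following property. Let $K$ be a compact subset of a noncompact oriented 3-manifold, with $\operatorname{inj}\le\iota$ on $K$. Then $K$ lies in the interior of a compact 3-submanifold $G$ that is cut by finitely many disjoint tori into Seifert fibred pieces. All cutting tori and all fibres have diameter at most $\delta$.

This is the three-dimensional form of the existence of an F-structure of positive rank with small orbits. The cutting tori are two-dimensional orbits, and each Seifert fibre lies in an orbit.

**(D) Completion** [Ho, Corollaire IV.1.2]. Let $0<r\le1$. An open subset $U$ carries a complete metric with $|Rm|\le Cr^{-2}$ that equals the original metric at distance more than $r$ from $\partial U$.

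Suppose Proposition 8 fails for a sequence $(M_i,E_i)$ with $\varepsilon_i\to0$. We take $i$ large and omit it from the notation.

### Step 1: drilling and unwrapping

Choose $p$ with $d(p,E)=1$. By (A), $\operatorname{inj}(p)\to0$, so (B) applies. Put $\Gamma=\{|f|\le1\}$. Follow a shortest path from $E$ to $\{|f|\le3\}$, and let $A$ be the component of $\{2<|f|<4\}$ in which it ends. For either value of $k$, we have $A\cong\mathbb T^2\times\mathbb R$.

Let $M'$ be the component of $M\setminus\Gamma$ containing $A$. Let $Z_\lambda\subset M'$ be the set of points joined to $E$ by a path of length less than $\lambda$ that stays at distance more than $1/\lambda$ from $\Gamma$. By (B), $A\subset Z_\lambda$ for some $\lambda\ge4$ independent of $i$.

By (A) and $(*)_\varepsilon$, every point of $Z_\lambda$ carries a geodesic loop of length $o(1)$ that is null-homotopic in $Z_{2\lambda}$. The same holds with $\lambda$ replaced by $2\lambda$.

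Complete $M'$ by (D), without changing the metric on $Z_{4\lambda}$. Let $W$ be its universal cover, and let $W_0\subset W$ be the preimage of $Z_{2\lambda}$. The curvature of $W$ is bounded independently of $i$. The short loops lift to loops, so $\operatorname{inj}=o(1)$ uniformly on $W_0$.

The short loop at a point of $A\cap\{|f|=3\}$ is nontrivial in $\pi_1(A)$, by the last property in (B). So the map $\pi_1(A)=\mathbb Z^2\to\pi_1(M')$ has nontrivial kernel. This kernel has rank exactly one. Indeed, $A$ is parallel to a boundary torus of the oriented manifold $\overline{M'}$, and two boundary curves that both bound have intersection number zero.

Let $Y\subset W_0$ be a component of the preimage of $A$. Then $Y\cong S^1\times\mathbb R^2$. The short loop generates $H_1(Y;\mathbb Q)$, so
$$H_1(Y;\mathbb Q)\longrightarrow H_1(W_0;\mathbb Q)\quad\text{is zero}.\tag{10}$$

Lift a closed curve in $A\cap\{|f|=3\}$ that has infinite order in $\pi_1(M')$. This gives a proper curve $\omega:\mathbb R\to Y$ and a deck transformation $\theta$ with $\theta Y=Y$ and $\omega(s+1)=\theta\omega(s)$. In particular, $W$ is noncompact. The closed $r$-neighbourhood of $\omega$ lies in $Y$, for some $r\in(0,1)$ independent of $i$.

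Fix $i$ so large that (C), suitably rescaled, applies to compact subsets of $W_0$ with $\delta=r/4$.

### Step 2: two distant fibres in one Seifert piece

Choose a compact solid torus $H\subset Y$ whose interior contains the closed $r$-neighbourhood of $\omega([0,1])$. The family $H_j=\theta^jH$ is locally finite in $W$. Make the following choices in order.

1. Let $K_0$ be the union of those $H_j$ that contain $\omega(0)$.
2. By (10), choose a compact $K\subset W_0$ containing $K_0$, in which every loop of $K_0$ bounds a rational 2-chain.
3. Since $W$ is simply connected, choose a compact $K'\supset N_1(K)$ in which every loop of $N_1(K)$ bounds. Here the neighbourhood is taken in $W$.
4. Choose $L>0$ such that no $H_j$ containing $\omega(L)$ meets $K'$.

Apply (C) to $K\cup\omega([0,L])$, obtaining $G$. Each cutting torus that meets $\omega([0,L])$ lies, with its $2\delta$-neighbourhood, in some $H_j$. It therefore bounds a compact region inside that $H_j$. Since $W$ is noncompact, any two such regions are nested or disjoint. None contains both $\omega(0)$ and $\omega(L)$.

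Consider the parts of $\omega([0,L])$ outside the maximal regions, together with thin outer collars of those regions. This set is connected and meets no cutting torus, so it lies in a single Seifert piece $P$. Choose regular fibres near the two ends of the curve, using the outer collar when an endpoint lies in a maximal region. We obtain regular fibres in the interior of $P$ with
$$b\subset K_0,\qquad b'\cap K'=\emptyset .$$

### Step 3: linking numbers

All homology is now rational. Since $W$ is simply connected, linking numbers are defined in $W$, and every closed connected surface in $W$ separates. In particular, $W$ contains no Klein bottle, so the base of $P$ is orientable.

Let $T_1,\dots,T_m$ be the boundary tori of $P$. They cut off disjoint complementary regions $X_1,\dots,X_m$. On $T_j$ choose a fibre $b_j$ and a curve $s_j$ that crosses each fibre once. With consistent orientations, the only linear relation among $b,s_1,\dots,s_m$ in $H_1(P)$ is
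$$s_1+\dots+s_m=eb,\qquad e\in\mathbb Q.\tag{11}$$
In $H_1(P\setminus b')$, the two sides of (11) differ by a meridian of $b'$.

Let $J=\{j:T_j\cap K\ne\emptyset\}$. For $j\in J$, the torus $T_j$ is a cutting torus, because $K\subset\operatorname{int}G$. So it lies in $N_1(K)$. The choice of $K'$ gives
$$\operatorname{lk}(b,b')=0,\qquad\operatorname{lk}(s_j,b')=0\quad(j\in J).\tag{12}$$
The relation in $H_1(P\setminus b')$ now gives $\sum_{j=1}^m\operatorname{lk}(s_j,b')=\pm1$. Hence $J\ne\{1,\dots,m\}$. By (11), the classes $b$ and $s_j$ for $j\in J$ are therefore linearly independent in $H_1(P)$.

Cut a chain in $K$ bounded by $b$ along $\partial P$. This gives
$$b=\sum_{j\in J}v_j\quad\text{in }H_1(P),$$
where each $v_j\in H_1(T_j)$ bounds in $X_j$. By the independence just proved, every $v_j$ is a multiple of $b_j$, and at least one is nonzero. So $b_j$ bounds a rational chain in $X_j$ for some $j\in J$.

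Join $b'$ to this $b_j$ by an annulus of regular fibres in $P$, and attach that chain. The result is a chain bounded by $b'$. It meets a copy of $s_j$, pushed slightly into $P$, exactly once. Thus $\operatorname{lk}(s_j,b')=\pm1$, contradicting (12). This proves Proposition 8 and completes the proof of Theorem 1. ∎

**Remark.** Proposition 8 fails in dimension four. Take $M=S^3\times\mathbb R$ with a collapsed Berger metric on $S^3$, and $E=S^3\times[0,\infty)$. Removing hypothesis (b) for $n\ge4$ would therefore need a further idea.
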